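\documentclass[11pt]{amsproc}
\usepackage{amsmath,amssymb}
\def\R{\mathbb{R}}
\def\S{\mathbb{S}}
\def\cK{\mathcal{K}}
\def\cJ{\mathcal{J}}
\def\cP{\mathcal{P}}
\def\g{\mathfrak{g}}
\def\II{\mathrm{II}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\cof}{cof}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\begin{document}

\title[The Minkowski problem in unimodular Lie groups]{The Minkowski problem in three-dimensional unimodular Lie groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which measures on $\S^2$ are area measures, with respect to the left invariant Gauss map, of compact convex sets in a three-dimensional unimodular Lie group. The answer consists of Minkowski's two conditions and one explicit upper bound given by the Lie bracket. It applies to arbitrary measures and to every left invariant metric on $\mathrm{Nil}_3$, $\mathrm{Sol}_3$, $\widetilde{\mathrm E}(2)$, $\widetilde{\mathrm{SL}}(2,\R)$ and $\mathrm{SU}(2)$. For smooth positive data strictly below the bound, we prove that the solution is a smooth ovaloid, unique up to left translations among all compact convex sets.
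\end{abstract}
\maketitle

\section{Introduction}

In 1903, H. Minkowski \cite{Mi} asked how the area of a convex surface can be distributed among its normal directions. His answer, as completed by A.D. Alexandrov and by Fenchel and Jessen (see \cite[Chapter 8]{Sc}), is the following.

\begin{theorem}\label{classical}
A finite Borel measure $\mu$ on $\S^2$ is the area measure of a convex body in $\R^3$ if and only if it is not concentrated on a great circle and $\int_{\S^2}v\,d\mu=0$. The body is unique up to translations.
\end{theorem}

Nirenberg \cite{N1} and Pogorelov showed that the body is smooth when $\mu$ has a smooth positive density.

The Gauss map has a natural substitute in a Lie group with a left invariant metric: one left translates the unit normal to the identity. This map is the basis of the classification of constant mean curvature spheres in homogeneous three-manifolds \cite{MMPR}. G\'alvez and Mira \cite{GM1,GM2} used it to carry Alexandrov's uniqueness problem for spheres of prescribed curvature to these spaces. Their theorems assume that one solution is given, and so leave open which data can be prescribed. Recently, G\'alvez, Lian and Zhang \cite{GLZ} answered this for the Gauss curvature of smooth strictly convex spheres in the round $\S^3$.

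In this paper we solve the existence part of the Minkowski problem, for arbitrary measures, in every three-dimensional unimodular Lie group. Some notation is needed first. Let $X$ be such a group, simply connected and with a left invariant metric. By \cite{Mil}, it has a left invariant orthonormal frame with
\[
[E_2,E_3]=c_1E_1,\qquad [E_3,E_1]=c_2E_2,\qquad [E_1,E_2]=c_3E_3 .
\]
We use this frame to identify the Lie algebra $\g$ with $\R^3$. We write $dA$ for the area measure of the unit sphere $\S^2\subset\g$, and we put
\[
\sigma(v)=\tfrac12\,(c_1v_1^2+c_2v_2^2+c_3v_3^2).
\]

The cosets of the one-parameter subgroups of $X$ are the straight lines of a flat projective structure, and so $X$ has a natural class of convex sets (Definition \ref{defconv}). In $\R^3$ and $\mathrm{Nil}_3$ these are the usual convex sets in exponential coordinates. In $\mathrm{SU}(2)$ and $\widetilde{\mathrm{SL}}(2,\R)$ they are the convex sets of spherical and anti-de Sitter geometry, respectively.

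\begin{definition}
\emph{Let $K\subset X$ be a compact convex set, and let $\nu$ be the left invariant Gauss map given by its outer normal, which exists almost everywhere on $\partial K$. The \emph{area measure} of $K$ is
\[
\mu_K(\beta)=\mathrm{Area}\{p\in\partial K:\nu(p)\in\beta\},\qquad \beta\subset\S^2 .
\]
If $\dim K=2$, both sides of $K$ are counted. We call $K$ \emph{degenerate} if $\dim K\le1$, or if $\dim K=2$ and $\nu$ is constant on each side.}
\end{definition}

\begin{theorem}\label{main}
A finite Borel measure $\mu$ on $\S^2$ is the area measure of a non-degenerate compact convex set $K\subset X$ if and only if:
\begin{enumerate}
\item $\mu$ is not concentrated on a great circle.
\item $\int_{\S^2}v\,d\mu=0$.
\item $\sigma^2\mu\le dA$ as measures.
\end{enumerate}
Moreover, $K$ has interior points unless equality holds in {\rm(3)} on some open set.
\end{theorem}

Condition (3) is void in $\R^3$. In the round $\S^3$ it says that $\mu\le dA$. In the non-compact groups $\sigma$ may vanish, and then $\mu$ can have a singular part, carried by $\{\sigma=0\}$. For example:

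\begin{corollary}
In the Heisenberg space with bundle curvature $\tau$, a measure $\mu$ is the area measure of a non-degenerate compact convex set if and only if it satisfies Minkowski's two conditions and $\tau^2v_3^4\,\mu\le dA$.
\end{corollary}

Our second result concerns smooth data. By an \emph{ovaloid} we mean a closed connected immersed surface that is locally strictly convex, oriented by its outer normal. We write $\cK$ for the Jacobian of its Gauss map. In $\R^3$ and in the round $\S^3$, $\cK$ is the Gauss curvature.

\begin{theorem}\label{smooth}
Let $f\in C^\infty(\S^2)$ be positive. There is an ovaloid in $X$ with $\cK=1/(f\circ\nu)$ if and only if
\begin{equation}\label{adm}
\int_{\S^2}v\,f(v)\,dA=0\qquad\text{and}\qquad\sigma^2f<1 .
\end{equation}
In that case the ovaloid is embedded. Up to left translations, the body that it bounds is the only compact convex set with area measure $f\,dA$.
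\end{theorem}

\begin{remark}
We do not prove uniqueness for every measure in Theorem \ref{main}, and it can fail when {\rm(3)} is an equality (Example \ref{lunes}). It does hold for a residual set of measures (Corollary \ref{generic}).
\end{remark}

The paper is arranged as follows. Section \ref{sec2} describes the projective model of $X$ and its convex sets. In Section \ref{sec3} we derive an elliptic system for the radii of curvature of an ovaloid, and we use it in Section \ref{sec4} to construct ovaloids. Section \ref{sec5} proves Theorem \ref{main} and completes the proof of Theorem \ref{smooth}. Section \ref{sec6} contains some final remarks.

For the round $\S^3$, the existence and uniqueness of the ovaloid in Theorem \ref{smooth} is the theorem of \cite{GLZ}. Sections \ref{sec3} and \ref{sec4} follow the scheme of that paper. It introduced the inhomogeneous Codazzi equation for the radii of curvature, and combined it with the Miranda--Nirenberg estimate and with an index argument in the manner of Hopf and \cite{GM1,GM2}. Those estimates depend on two derivatives of the density, and so they do not reach general measures. Minkowski's variational method is not available either, since there are no mixed volumes in $X$. The main new step is Proposition \ref{diam}, which bounds the size of a convex body in a non-compact group by weakly continuous quantities of its area measure. A different Minkowski problem in Heisenberg groups, based on horizontal convexity, is studied in \cite{CZZ}.

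\section{Unimodular Lie groups and their convex sets}\label{sec2}

Let $L=\mathrm{diag}(c_1,c_2,c_3)$, so that $[u,v]=L(u\times v)$ and $2\sigma(v)=\langle Lv,v\rangle$. Since $X$ is unimodular, its left invariant vector fields are divergence free. Let $\omega=x^{-1}dx$ be the Maurer--Cartan form. On an oriented surface $\Sigma$ with Gauss map $\nu$ and area form $dA_\Sigma$, the Maurer--Cartan equation reads
\begin{equation}\label{MC}
d\omega=-L\nu\,dA_\Sigma .
\end{equation}
We identify $T_p\Sigma$ with $\nu(p)^\perp$ by means of $\omega$, and we write $Jw=\nu\times w$.

\subsection{The projective model}
This model is classical; see \cite{Da,FS} for the geometries that appear. Let $L^\sharp=\mathrm{diag}(c_2c_3,c_3c_1,c_1c_2)$. Consider the unital algebra $\R\oplus\g=\R^4$, with product and norm
\[
uv=-\tfrac14\langle L^\sharp u,v\rangle+\tfrac12L(u\times v),\qquad
q(x_0+u)=x_0^2+\tfrac14\langle L^\sharp u,u\rangle\qquad(u,v\in\g).
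\]
When all $c_i>0$ this is the quaternion algebra in a rescaled basis. Associativity of the product and multiplicativity of $q$ are polynomial identities in the $c_i$, so they hold in general.

The identity component $G$ of $\{q=1\}$ is a Lie group with Lie algebra $\g$, and $X$ is its universal cover. Radial projection identifies $G$ with an open subset of the unit sphere $\S^3\subset\R^4$. Up to the order and a common sign of the $c_i$, the possibilities are these.

\begin{center}
\begin{tabular}{|c|c|c|}
\hline
Signs of $c_1,c_2,c_3$ & $X$ & $G\subset\S^3$\\ \hline
\rule{0cm}{.4cm}$+,+,+$ & $\mathrm{SU}(2)$ & $\S^3$\\
$+,+,-$ & $\widetilde{\mathrm{SL}}(2,\R)$ & an open solid torus\\
$+,+,0$ & $\widetilde{\mathrm E}(2)$ & the complement of a great circle\\
$+,-,0$ & $\mathrm{Sol}_3$ & an open lune\\
$+,0,0$ & $\mathrm{Nil}_3$ & an open hemisphere\\
$0,0,0$ & $\R^3$ & an open hemisphere\\ \hline
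\end{tabular}
\end{center}

\noindent In each case, $\S^3\setminus G$ is either empty, or connected and containing a great circle.

Left translations are linear in $\R^4$, and so they act projectively on $\S^3$. Since $u^2\in\R$ for $u\in\g$, the curves $t\mapsto x\exp(tu)$ trace the components of the intersections of great circles with $G$. We call them \emph{lines}. An \emph{affine chart} is the central projection of an open hemisphere onto $\R^3$.

\begin{definition}\label{defconv}
\emph{A non-empty compact set $K\subset G$ is \emph{convex} if the cone over $K$ in $\R^4$ is convex and is not a linear subspace. Equivalently, the cone is convex and $K$ lies in a closed hemisphere centered at a point of $K$. Such a set is contractible. The compact convex sets of $X$ are the lifts of these sets.}
\end{definition}

The second description shows that a Hausdorff limit of convex sets is convex, provided that it lies in $G$. Spheres and convex sets lift to $X$, so from now on we work in $G$.

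\subsection{Ovaloids}
Let $\II$ be the symmetric part of the endomorphism $d\nu$ of $T\Sigma$. Differentiating $\langle\nu,\omega\rangle=0$ on $\Sigma$ and using \eqref{MC}, we find the skew part of $d\nu$:
\begin{equation}\label{dnu}
d\nu=\II+\sigma(\nu)J,\qquad\cK=\det d\nu=\det\II+\sigma(\nu)^2 .
\end{equation}
If a curve in $\Sigma$ has left trivialized velocity $w$, then $\langle\II w,w\rangle=-\langle w',\nu\rangle$. Hence $\II$ is the second fundamental form for the torsion free connection whose geodesics are the curves $x\exp(tu)$. This connection is projectively equivalent to the flat connection of any affine chart. So, in such a chart, $\II$ is the Euclidean second fundamental form multiplied by a smooth positive function of the point and the normal.

Thus, an ovaloid is a closed connected oriented surface with $\II>0$. By \eqref{dnu}, its Gauss map is a covering, and hence a diffeomorphism. By do Carmo and Warner \cite{CW}, it is embedded in $\S^3$ and bounds a convex body $K$ contained in an open hemisphere. The set $\S^3\setminus G$, if non-empty, is connected, misses $\partial K$ and is not contained in an open hemisphere. Therefore $K\subset G$.

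The area measure of $K$ is $f\,dA$, where $f\circ\nu=1/\cK$. We call $f$ the \emph{density} of the ovaloid. The divergence theorem for left invariant fields gives $\int_{\partial K}\nu\,dA_\Sigma=0$, and \eqref{dnu} gives $\cK>\sigma(\nu)^2$. This proves:

\begin{lemma}\label{nec}
The density of any ovaloid satisfies \eqref{adm}.
\end{lemma}

\subsection{Continuity of the area measure}\label{supp}
We recall from \cite[Section 4.2]{Sc} that a compact convex set $K\subset\R^3$ has \emph{support measures} $\Theta_0,\Theta_1,\Theta_2$ on the space of pairs (point, Euclidean unit normal). They depend weakly continuously on $K$ in the Hausdorff metric. Their restrictions over an open set $U$ depend only on $K\cap U$. The measure $\Theta_2$ is the Euclidean area of $\partial K$, with both sides counted if $\dim K=2$, and it is zero if $\dim K\le1$. When $\partial K$ is smooth, $\Theta_1$ and $\Theta_0$ are the area weighted by the mean curvature and the Gauss curvature.

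For a convex set $K\subset G$, let $\mathfrak a_K$ be the measure on $G\times\S^2$ obtained by pushing forward the area of $\partial K$ under $p\mapsto(p,\nu(p))$. In an affine chart, $\nu$ is a smooth function of the point and the Euclidean normal, and $\mathfrak a_K$ is a smooth positive multiple of $\Theta_2$.

Suppose that $K_j\to K$, and let $B$ be a small closed ball in an affine chart, centered at a point of $K$. Then $K_j\cap B\to K\cap B$. A partition of unity now gives the first assertion below.

\begin{lemma}\label{cont}
If compact convex sets $K_j$ converge to $K\subset G$, then $\mathfrak a_{K_j}\to\mathfrak a_K$ and $\mu_{K_j}\to\mu_K$ weakly. Every compact convex set in $G$ is a limit of bodies bounded by ovaloids.
\end{lemma}

\begin{proof}
It remains to prove the second assertion. Let $c\in K$ be the center of a closed hemisphere containing $K$. The sets $K\cap\{x\in\S^3:x\cdot c\ge\varepsilon\}$ converge to $K$ as $\varepsilon\to0$. Each of them lies in an affine chart, where it is a limit of smooth bodies with positive curvature. These eventually lie in the open set $G$.
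\end{proof}

\section{An elliptic system for the radii of curvature}\label{sec3}

Let $x:\S^2\to G$ be the inverse of the Gauss map of an ovaloid with density $f$. Then $W=x^{-1}dx$ is an endomorphism of $T\S^2$, inverse to $d\nu$. By \eqref{dnu},
\begin{equation}\label{W}
W=S-\sigma fJ,\qquad S:=f\cof\II>0,\qquad\det W=f .
\end{equation}
Let $\nabla$ be the Levi-Civita connection of $\S^2$. For an endomorphism $T$ of $T\S^2$, put $d^\nabla T=(\nabla_{e_1}T)e_2-(\nabla_{e_2}T)e_1$, where $\{e_1,e_2\}$ is a positive orthonormal basis.

\begin{lemma}\label{system}
The symmetric tensor $S$ satisfies
\begin{equation}\label{sys}
\det S=f(1-\sigma^2f),\qquad d^\nabla S=-f\,(Lv)^\top-\nabla(\sigma f),
\end{equation}
where $(Lv)^\top$ is the part of $Lv$ tangent to $\S^2$ at $v$.
\end{lemma}

\begin{proof}
The first equation follows from $\det W=\det S+\sigma^2f^2$. The pullback of \eqref{MC} is $dW=-fLv\,dA$, and its tangent part is $d^\nabla W=-f(Lv)^\top$. Finally, $d^\nabla(hJ)=-\nabla h$ for any function $h$.
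\end{proof}

Both right-hand sides in \eqref{sys} depend only on $f$, and not on the surface. The next two lemmas exploit this fact.

\begin{lemma}\label{rigid}
Let $P,V$ be smooth symmetric endomorphisms of $T\S^2$, with $P>0$, $d^\nabla V=0$ and $\tr(P^{-1}V)=0$. Then $V=0$.
\end{lemma}

\begin{proof}
Let $z$ be a conformal parameter for the metric $\langle P\cdot,\cdot\rangle$. The trace condition gives $\langle V\cdot,\cdot\rangle=Q\,dz^2+\overline Q\,d\bar z^2$. Expanding
\[
\langle(\nabla_{\partial_{\bar z}}V)\partial_z,\partial_z\rangle=\langle(\nabla_{\partial_z}V)\partial_{\bar z},\partial_z\rangle
\]
in Christoffel symbols, we get $Q_{\bar z}=\alpha Q+\beta\overline Q$ for smooth functions $\alpha,\beta$. By the similarity principle \cite{Ve}, either $Q\equiv0$, or its zeros are isolated and have positive winding number. The second case is impossible, since the winding numbers of a quadratic differential on the sphere add up to $-4$.
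\end{proof}

\begin{corollary}\label{uniq}
Two ovaloids with the same density differ by a left translation.
\end{corollary}

\begin{proof}
By \eqref{sys}, $V=S_1-S_2$ satisfies $d^\nabla V=0$ and
\[
\tr(\cof(S_1+S_2)V)=2(\det S_1-\det S_2)=0 .
\]
So $S_1=S_2$ by Lemma \ref{rigid}. Hence $x_1^{-1}dx_1=x_2^{-1}dx_2$, and $x_1x_2^{-1}$ is constant.
\end{proof}

\begin{lemma}\label{C2}
Put $\phi=f(1-\sigma^2f)$. The eigenvalues of $S$ lie between two positive constants that depend only on $X$, $\|f\|_{C^2}$ and $\min\phi$.
\end{lemma}

\begin{proof}
In an orthonormal frame, \eqref{sys} says that $S_{ij,k}-S_{ik,j}$ and its covariant derivative are bounded in terms of $\|f\|_{C^2}$. Commuting derivatives on the unit sphere, we obtain
\[
\Delta S_{ij}=(\tr S)_{,ij}+2S_{ij}-(\tr S)\delta_{ij}+O(1).
\]
By concavity of $\log\det$, we have $\Delta\log\phi\le\tr(S^{-1}\Delta S)$. So, at a maximum point of $\tr S$,
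\[
\Delta\log\phi\le4-(\tr S-C)\tr S^{-1}.
\]
Since $\tr S^{-1}=\tr S/\phi$, this bounds $\tr S$ from above. The lower bound follows from $\det S=\phi$.
\end{proof}

\section{Ovaloids of prescribed curvature}\label{sec4}

In this section we prove:

\begin{theorem}\label{exist}
Every positive $f\in C^\infty(\S^2)$ satisfying \eqref{adm} is the density of an ovaloid.
\end{theorem}

\begin{proof}
A small Euclidean sphere in an affine chart is an ovaloid. Let $f_0$ be its density. By Lemma \ref{nec}, all the functions $f_t=(1-t)f_0+tf$, $t\in[0,1]$, are positive and satisfy \eqref{adm}. Let $I$ be the set of those $t$ for which $f_t$ is the density of an ovaloid. Since $0\in I$, the theorem follows from the next two claims.

\medskip
{\bf Claim 1:} \emph{$I$ is open.}

Let $\Sigma$ be an ovaloid with density $f_{t_0}$. For small $\varphi\in C^{2,\alpha}(\Sigma)$, let $\nu_\varphi$ and $\cK_\varphi$ be the Gauss map and its Jacobian for the normal graph $\Sigma_\varphi$. For $a\in\R^3$, put
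\[
\mathcal F(\varphi,a,t)=\frac1{\cK_\varphi}-f_t\circ\nu_\varphi-\langle a,\nu_\varphi\rangle\in C^{\alpha}(\Sigma).
\]
Its derivative in $(\varphi,a)$ at $(0,0,t_0)$ has the form $(\varphi,a)\mapsto\cJ\varphi-\langle a,\nu\rangle$. By \eqref{dnu}, the principal part of $\cJ$ is a non-vanishing multiple of $\tr(\cof\II\cdot\nabla^2\varphi)$. So $\cJ$ is elliptic, and the derivative is Fredholm of index $3$.

Suppose that $\cJ\varphi=\langle a,\nu\rangle$. Then $\varphi$ is smooth. Let $x^s,W^s,S^s,f^s$ be the objects of Section \ref{sec3} for the ovaloids $\Sigma_{s\varphi}$, and denote by a dot the derivative at $s=0$. Since
\[
\mathcal F(s\varphi,0,t_0)=(f^s-f_{t_0})\circ\nu_{s\varphi},
\]
we have $\dot f(v)=\langle a,v\rangle$. By Lemma \ref{nec}, $\int v\dot f\,dA=0$. Hence $a=0$ and $\dot f=0$.

Differentiating \eqref{sys} now gives $d^\nabla\dot S=0$ and $\tr(S^{-1}\dot S)=0$. By Lemma \ref{rigid}, $\dot S=0$, and so $\dot W=0$. Then $d(\dot xx^{-1})=\mathrm{Ad}_x\dot W=0$. This means that $\varphi$ is the normal component of a right invariant field. Therefore the kernel has dimension at most $3$, and the derivative is surjective.

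By the implicit function theorem, for $t$ near $t_0$ there is a small solution $(\varphi,a)$ of $\mathcal F(\varphi,a,t)=0$. By elliptic regularity, $\Sigma_\varphi$ is a smooth ovaloid. Its density is $f_t+\langle a,v\rangle$, and Lemma \ref{nec} forces $a=0$.

\medskip
{\bf Claim 2:} \emph{$I$ is closed.}

By Lemma \ref{C2} and \eqref{W}, the ovaloids with $t\in I$ have bounded diameter, and their forms $\II$ lie between two positive constants. After left translations they lie in a fixed compact subset of $G$. In affine charts they are local graphs $z(y)$ over discs of a fixed size, with uniform $C^2$ bounds and uniformly positive Hessians.

By \eqref{dnu}, these graphs solve equations $\det D^2z=F_t(y,z,Dz)$, where the functions $F_t$ are smooth, positive and uniformly controlled. Nirenberg's estimate for uniformly elliptic equations in two variables \cite{N2} gives interior $C^{2,\alpha}$ bounds, and Schauder theory bounds all higher derivatives. So, if $t_j\in I$ and $t_j\to t$, a subsequence of the ovaloids converges smoothly to an ovaloid with density $f_t$.
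\end{proof}

\section{Convex sets of prescribed area measure: proof of Theorem \ref{main}}\label{sec5}

For a measure $\mu$ on $\S^2$ and a unit vector $e\in\g$, let
\[
\Phi_\mu(e)=\tfrac12\int_{\S^2}|\langle e,v\rangle|\,d\mu .
\]
Condition (1) of Theorem \ref{main} says that $\min\Phi_\mu>0$.

\subsection{The size estimate}

\begin{proposition}\label{diam}
Given $A,m>0$, there is a constant $D_0=D_0(X,A,m)$ with the following property. If $K\subset G$ is bounded by an ovaloid of area at most $A$, and $\Phi_{\mu_K}\ge m$, then
\[
K\subset\{p\exp u:|u|\le D_0\}\qquad\text{for every }p\in K .
\]
\end{proposition}

\begin{proof}
Since $K$ is convex and lies in an open hemisphere, any $x,y\in K$ are joined by a unique segment $\{x\exp(tu):0\le t\le1\}\subset K$. We write $u=\ell(x,y)$. This vector is the integral of $\omega$ along the segment, so $\ell(y,x)=-\ell(x,y)$. By convexity,
\begin{equation}\label{support}
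\langle\nu(y),\ell(y,z)\rangle\le0\qquad\text{for all }y\in\partial K,\ z\in K .
\end{equation}

For a unit vector $e$, the flow $x\mapsto x\exp(te)$ preserves volume, and its orbits are lines. An orbit through the interior of $K$ meets $K$ in one segment, which we call an \emph{$e$-chord}. The flow maps entry points to exit points, and it preserves the flux measure $|\langle e,\nu\rangle|\,dA_\Sigma$. We regard this as a measure on the set of $e$-chords. Its total mass is $\Phi(e):=\Phi_{\mu_K}(e)$, and the integral of the chord length is $\mathrm{Vol}(K)$.

\medskip
{\bf Claim 1:} \emph{Every triangle $T\subset K$ has area at most $A/2$. Moreover, with $a=\|L\|A/2$,}
\begin{equation}\label{tri}
|\ell(x,y)+\ell(y,z)+\ell(z,x)|\le a\qquad\text{for all }x,y,z\in K .
\end{equation}

An $e$-chord crosses $T$ transversally at most once. So $\int_T|\langle e,\nu_T\rangle|\le\Phi(e)$, where $\nu_T$ is the Gauss map of $T$. Averaging over $e\in\S^2$ gives the bound for the area. Then \eqref{tri} follows from \eqref{MC} and Stokes' theorem.

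\medskip
Now let $D=\max|\ell|$ on $K\times K$. Choose $p_0,p_1\in K$ and a unit vector $e$ with $\ell(p_0,p_1)=De$. We must bound $D$. Define $t(y)=\langle\ell(p_0,y),e\rangle$, so that $t(p_0)=0$ and $t(p_1)=D$.

\medskip
{\bf Claim 2:} \emph{There is a constant $b=b(X,A)$ such that}
\begin{equation}\label{line}
|\ell(y,z)-(t(z)-t(y))\,e|\le b\qquad\text{for all }y,z\in K .
\end{equation}

By \eqref{tri}, it is enough to bound $\rho=|e\times\ell(p_0,y)|$ for $y\in K$. We may assume that $\rho\ge2a+2$. For $0\le s\le D$, put
\[
\gamma(s)=p_0\exp(se),\qquad u(s)=\ell(\gamma(s),y),\qquad\hat u=u/|u| .
\]
By \eqref{tri}, $|se+u(s)-\ell(p_0,y)|\le a$. Hence $|e\times u(s)|\ge\rho/2\ge1$. Since $|u(s)|\le D$, we get
\begin{equation}\label{angle}
|u(s)|\ge1,\qquad|e\times\hat u(s)|\ge\frac{\rho}{2D}.
\end{equation}

The map $F(s,r)=\gamma(s)\exp(r\hat u(s))$ therefore sends $[0,D]\times[0,1)$ injectively into the triangle $T$ with vertices $p_0,p_1,y$. We have $F^{-1}\partial_rF=\hat u$. By the Maurer--Cartan equation, $Z=F^{-1}\partial_sF$ satisfies
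\[
\partial_rZ+[\hat u,Z]=\hat u'(s),\qquad Z(s,0)=e .
\]
Fix $s$, and let $Y(r)$ be the projection of $Z(s,r)$ to the plane $\hat u^\perp$. The area element of $F$ is $|Y|\,dr\,ds$. Also, $Y'+MY=w$ for a constant vector $w$ and a constant $2\times2$ matrix $M$ with $\|M\|\le\|L\|$.

For each such $M$, the expression $\int_0^1|Y|\,dr$ is a norm on the four-dimensional space of data $(Y(0),w)$, and it depends continuously on $M$. By compactness, $\int_0^1|Y|\,dr\ge c|Y(0)|$ for a constant $c=c(X)>0$. Using Claim 1 and \eqref{angle}, we obtain
\[
\frac A2\ge\mathrm{Area}(T)\ge c\int_0^D|e\times\hat u(s)|\,ds\ge\frac{c\rho}2 .
\]
So $\rho\le A/c$, and the claim is proved.

\medskip
{\bf Claim 3:} \emph{If $D\ge6b$, then $\Phi(e)\le9bA/D$.}

Let $e'$ be a unit vector orthogonal to $e$. By \eqref{line}, every $e'$-chord has length at most $b$. Hence
\begin{equation}\label{vol}
\mathrm{Vol}(K)\le b\,\Phi(e')\le bA/2 .
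\end{equation}
Next, apply \eqref{support} and \eqref{line} with $z=p_1$ and with $z=p_0$. On $\partial K$ this gives
\[
\langle e,\nu\rangle\le\frac{3b}D\ \text{ where }t\le\frac{2D}3,\qquad
\langle e,\nu\rangle\ge-\frac{3b}D\ \text{ where }t\ge\frac D3 .
\]
So the $e$-chords that leave $K$ at a point with $t\le2D/3$ have total flux at most $3bA/D$. The same is true for those that enter $K$ at a point with $t\ge D/3$.

By \eqref{line}, every other $e$-chord has length at least $D/3-b\ge D/6$. By \eqref{vol}, these chords have total flux at most $3bA/D$. Adding the three contributions proves the claim.

\medskip
Since $\Phi(e)\ge m$, we conclude that $D\le\max\{6b,\,9bA/m\}$.
\end{proof}

\subsection{Approximation of the data}

\begin{lemma}\label{dense}
If $\mu$ satisfies conditions {\rm(2)} and {\rm(3)} of Theorem \ref{main}, then there are positive functions $f_j\in C^\infty(\S^2)$ satisfying \eqref{adm} such that $f_j\,dA\to\mu$ weakly.
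\end{lemma}

\begin{proof}
Let $\cP$ be the convex set of smooth positive functions $f$ with $\sigma^2f<1$. Suppose that $\mu$ is not in the weak closure of $\cP$. By the Hahn--Banach theorem, there is a continuous function $h$ with
\[
N:=\sup_{f\in\cP}\int hf\,dA<\int h\,d\mu .
\]
Take $f=\chi/(\sigma^2+\varepsilon)$, where $\chi$ is smooth and $0<\chi\le1$. Letting $\chi$ tend to the indicator function of $\{h>0\}$, we get
\[
\int\frac{h_+}{\sigma^2+\varepsilon}\,dA\le N\qquad\text{for every }\varepsilon>0 .
\]
Since $\sigma$ is Lipschitz, these integrals would be unbounded if $h$ were positive at some zero of $\sigma$. So $h\le0$ on $\{\sigma=0\}$, and (3) gives
\[
\int h\,d\mu\le\int_{\{\sigma\ne0\}}h_+\sigma^{-2}\,dA\le N .
\]
This is a contradiction.

Thus there are $g_j\in\cP$ with $g_j\,dA\to\mu$. By (2), $b_j=\int vg_j\,dA\to0$. Fix a constant function $k\in\cP$. If $b_j=0$, put $f_j=g_j$. Otherwise put
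\[
f_j=(1-\varepsilon_j)g_j+\varepsilon_j(k+\langle a_j,v\rangle),\qquad
\varepsilon_j=|b_j|^{1/2},\qquad a_j=-\frac{3(1-\varepsilon_j)}{4\pi\varepsilon_j}\,b_j .
\]
Then $\int vf_j\,dA=0$. Since $\varepsilon_j$ and $a_j$ tend to zero, $f_j\in\cP$ for large $j$, and $f_j\,dA\to\mu$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
Let $K$ be a non-degenerate compact convex set. Conditions (2) and (3) are preserved under weak limits, so they hold for $\mu_K$ by Lemmas \ref{nec} and \ref{cont}. We check (1) in two cases.

Suppose first that $\dim K=2$. Then $\II=0$, and so $d\nu=\sigma(\nu)J$ by \eqref{dnu}. As $\nu$ is not constant, it is a local diffeomorphism near some point, with Jacobian $\sigma(\nu)^2$. Hence $\sigma^2\mu_K\ge dA$ on an open set. This proves (1) in this case. It also proves the last assertion of the theorem.

Suppose now that $K$ has interior points, and that $\langle e,\nu\rangle=0$ almost everywhere on $\partial K$ for some $e\ne0$. By the divergence theorem, $K$ is invariant under the flow of $e$. So it contains a whole line through an interior point $x$. By compactness of $K$, this line is a full great circle. Then $-x\in K$, and the cone over $K$ is all of $\R^4$. This contradicts Definition \ref{defconv}, and so (1) holds.

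Conversely, let $\mu$ satisfy (1), (2) and (3), and take $f_j$ as in Lemma \ref{dense}. By Theorem \ref{exist}, there are bodies $K_j$, bounded by ovaloids, with $\mu_{K_j}=f_j\,dA$. After left translations, all of them contain the identity.

Their areas converge to $\mu(\S^2)$, and $\Phi_{\mu_{K_j}}\to\Phi_\mu>0$ uniformly. By Proposition \ref{diam}, the bodies $K_j$ lie in a fixed compact subset of $G$. So a subsequence converges to a compact convex set $K\subset G$, and $\mu_K=\mu$ by Lemma \ref{cont}. The area measure of a degenerate set is carried by two antipodal points, so (1) shows that $K$ is non-degenerate. \qed

\subsection{Regularity: proof of Theorem \ref{smooth}}
In view of Lemma \ref{nec}, Corollary \ref{uniq} and Theorem \ref{exist}, one statement remains to be proved. Let $f$ be smooth and positive and satisfy \eqref{adm}. We must show that any compact convex set $K$ with $\mu_K=f\,dA$ is bounded by an ovaloid. For $X=\R^3$ this follows from Theorem \ref{exist} and the uniqueness in Theorem \ref{classical}. So we assume that $L\ne0$. Then $\{\sigma=0\}$ has zero area.

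By Theorem \ref{main}, $K$ has interior points. Choose bodies $K_j\to K$ bounded by ovaloids, and let $x_j,S_j,f_j$ be as in Section \ref{sec3}. Then $f_j\,dA\to f\,dA$. By \eqref{W},
\[
\int_{\S^2}\tr S_j\,dA=\int_{\partial K_j}\tr\II\,dA_\Sigma .
\]
The right-hand side is bounded, by the continuity of $\Theta_1$. So the maps $x_j$ are bounded in $W^{1,1}$, and a subsequence converges almost everywhere to a map $x$.

The functions $f_j$ are equi-integrable. Indeed, $f_j\le\delta^{-2}$ on $\{|\sigma|\ge\delta\}$, while
\[
\limsup_j\int_{\{|\sigma|\le\delta\}}f_j\,dA\le\int_{\{|\sigma|\le\delta\}}f\,dA,
\]
and the last integral tends to zero with $\delta$. We may therefore pass to the limit in the identities
\[
\mathfrak a_{K_j}=(x_j,\mathrm{id})_*(f_j\,dA),\qquad
(\det\II)\,\mathfrak a_{K_j}=(x_j,\mathrm{id})_*\big((1-\sigma^2f_j)\,dA\big).
\]
This gives $\mathfrak a_K=(x,\mathrm{id})_*(f\,dA)$, and
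\[
(\det\II)\,\mathfrak a_{K_j}\longrightarrow(1/f-\sigma^2)\,\mathfrak a_K .
\]
In an affine chart, the left-hand side is a fixed smooth positive multiple of $\Theta_0(K_j)$. By Subsection \ref{supp}, $\Theta_0(K)$ is then a smooth positive multiple of $\Theta_2(K)$.

Consequently, $\partial K$ is locally the graph of a convex Lipschitz function $z(y)$ of two variables that solves $\det D^2z=F(y,z,Dz)$ in the Alexandrov sense, with $F$ smooth and positive. The right-hand side lies between two positive constants. In two variables this implies that $z$ is strictly convex (Alexandrov, Heinz), and then that $z\in C^{1,\alpha}$ (Caffarelli). The right-hand side is now H\"older continuous, so $z\in C^{2,\alpha}$ by Caffarelli's interior estimate. See \cite{Fi} for these three results. By Schauder theory $z$ is smooth, and $D^2z>0$. Hence $\partial K$ is an ovaloid. \qed

\section{Final remarks}\label{sec6}

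\subsection{Uniqueness for general measures}
The uniqueness in Theorem \ref{classical} does not extend to all the measures of Theorem \ref{main}.

\begin{example}\label{lunes}
In the round $\S^3$ we have $\sigma\equiv1$. A convex lune bounded by two halves of great spheres has boundary area $4\pi$. By condition {\rm(3)}, its area measure is $dA$, whatever its dihedral angle.
\end{example}

Let $\mathcal M$ be the set of measures satisfying (1), (2) and (3), with the weak topology. It is locally compact and metrizable, and hence a Baire space.

\begin{corollary}\label{generic}
For all $\mu$ in a dense $G_\delta$ subset of $\mathcal M$, the compact convex set with area measure $\mu$ is unique up to left translations.
\end{corollary}

\begin{proof}
Let $d_H$ be the Hausdorff distance of the left invariant metric of $G$. Let $\delta(\mu)$ be the supremum of $\inf_{g\in G}d_H(K,gK')$ over all pairs with $\mu_K=\mu_{K'}=\mu$. By compactness, the infimum vanishes only if $K$ is a left translation of $K'$.

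By Lemma \ref{cont}, the estimate of Proposition \ref{diam} passes to all compact convex sets. So, if $\mu_j\to\mu$ in $\mathcal M$, any solutions for $\mu_j$ subconverge, after left translations, to a solution for $\mu$. Thus $\delta$ is upper semicontinuous. It vanishes on a dense set, by Lemma \ref{dense} and Theorem \ref{smooth}. Hence $\{\delta=0\}$ is a dense $G_\delta$.
\end{proof}

We do not know whether uniqueness holds for every $\mu\in\mathcal M$ for which (3) is strict almost everywhere.

\subsection{Immersed surfaces}
For smooth data, convexity need not be assumed. Let $f$ be as in Theorem \ref{smooth}, satisfying \eqref{adm}. Let $\Sigma$ be a closed connected oriented surface immersed in $X$, of any genus, with $\cK=1/(f\circ\nu)$. By \eqref{dnu}, $\det\II>0$, so $\II$ is definite.

If $\II>0$, then $\Sigma$ is the ovaloid with density $f(v)$. If $\II<0$, then reversing the orientation turns $\Sigma$ into the ovaloid with density $f(-v)$. So, up to left translations, these are the only two closed oriented solutions, exactly as in $\R^3$.

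\subsection{The role of unimodularity}
In a non-unimodular group the left invariant fields are not all divergence free. The barycenter $\int v\,d\mu_K$ of a body is then a non-zero multiple of its volume, and condition (2) is no longer necessary. Theorems \ref{main} and \ref{smooth} therefore do not hold in that setting.

\end{document}
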